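\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\newcommand{\lra}{\longrightarrow}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cat}{\mathcal}
\newcommand{\tmf}{\text{\it tmf\/}}
\newcommand{\Tmf}{\text{\it Tmf\/}}
\newcommand{\TMF}{\text{\it TMF\/}}
\newcommand{\Mbar}{\overline{\cat M}}
\newcommand{\six}{\langle 6\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}

\begin{document}

\title[An Anderson-Brown-Peterson splitting of string bordism]{An Anderson-Brown-Peterson splitting of the $E(2)$-local string bordism spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

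\begin{abstract}
At the prime 2, we construct a map from the string bordism spectrum to an explicit wedge of connective spectra of topological modular forms with level structures, and show that it is an equivalence in Morava $K$-theory at every height. Up to suspension, only finitely many $E(2)$-local types of summands occur. We also show that before localization, string bordism is not a wedge of suspensions of finitely many finite $\tmf$-modules.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

In 1967, Anderson, Brown and Peterson \cite{ABP} used $KO$-Pontryagin classes to split the 2-local spectrum $MSpin$ into suspensions of three spectra, $ko$, $ko\langle 2\rangle$ and $H\F_2$. An analogue for $MString$ has been sought for a long time. Bahri and Mahowald \cite{BM} found the summand ${\cat A}/\!/{\cat A}(2)$ in its cohomology. Ando, Hopkins and Rezk \cite{AHR} realized the inclusion of this summand by a ring map
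$$\sigma\colon MString\lra \tmf$$
which refines the Witten genus. Devalapurkar proved that $\sigma$ is onto in homotopy \cite{Dev1}, and he deduced a section of $\sigma$ from several open conjectures \cite{Dev2}.

Less is known about the other summands. The low dimensional calculations of Davis \cite{Davis} and of Mahowald and Gorbounov \cite{MG} suggest that the next one is the 16-fold suspension of a connective version of $\TMF_0(3)$ (see \cite{MR, DM, Laures}). In the $K(2)$-local category, Laures and Schuster \cite{LS} showed that $MString$ becomes a wedge of Morava $E$-theories when it is smashed with a periodic form of Ravenel's spectrum $T(2)$. Tokic \cite{Tokic} replaced this factor with a finite Galois extension of the $K(2)$-local sphere.

In this paper we give a complete list of summands, with their degrees and multiplicities, which is correct at all heights at once and needs no auxiliary factor. Everything is localized at the prime 2.

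Let $\tmf(3)$ be the connective cover of the Hill-Lawson spectrum $\Tmf(3)$, with its action of $G=GL_2(\F_3)$ \cite{HL}. Let $\ell_1,\ldots,\ell_4$ be the lines in $\F_3^2$. For $j=1,2,4$ write $H_j\subset G$ for the stabilizer of the set $\{\ell_1,\ldots,\ell_j\}$. Thus $H_1$ corresponds to $\Gamma_0(3)$, the group $H_2$ is the normalizer of a split Cartan subgroup, and $H_4=G$. Let $\rho_j$ be the real permutation representation of $H_j$ on the $2j$ nonzero vectors of these lines. For $d\geq 0$ define the $\tmf$-module
\begin{equation}\label{Y}
Y_j(d)=\tau_{\geq 2d}\bigl(S^{2d\rho_j}\wedge \tmf(3)\bigr)^{hH_j}.
\end{equation}
Its rational homotopy starts in degree $4jd$, and $Y_4(0)=\tmf$. Some multiple of $\rho_j$ is a string bundle over $BH_j$. Hence, up to suspension, the spectra $Y_j(d)$ have only finitely many $E(2)$-localizations.

Define series $N_j=\sum_d m_j(d)\,q^{jd}$ by the equations
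\begin{align*}
N_4&=\prod_{k\geq 1}(1-q^{16k})^{-1},\\
N_4+(1+q^4)N_2&=\prod_{k\geq 2}(1-q^{4k})^{-1},\\
N_4+(1+q+2q^2+q^3+q^4)N_2+(1+q+q^2+q^3)N_1&=\prod_{k\geq 4}(1-q^{k})^{-1}.
\end{align*}

\begin{thm}\label{main}
There is a map
$$\Phi\colon MString\lra W=\bigvee_{j=1,2,4}\ \bigvee_{d\geq 0}Y_j(d)^{\vee m_j(d)}$$
which induces an isomorphism in $K(n)$-homology for all $0\leq n<\infty$. Its component in $Y_4(0)=\tmf$ is $\sigma$. In particular, $L_{E(2)}MString$ is a wedge of the $\tmf$-modules $L_{E(2)}Y_j(d)$.
\end{thm}

Here $K(0)=H\Q$. The wedge has finite type and begins with
$$W=\tmf\vee Y_1(4)\vee Y_1(8)\vee Y_2(4)\vee Y_1(11)\vee Y_1(12)^{\vee 3}\vee Y_1(13)\vee\cdots .$$
Since $8\rho_1$ is string, $Y_1(4)$ is a version of the expected summand $\Sigma^{16}\tmf_0(3)$. The theorem determines all periodic string bordism groups.

\begin{cor}\label{periodic}
For a finite spectrum $F$ of type $n\geq 1$ with a $v_n$-self map $v$, the map $\Phi$ induces an isomorphism $v^{-1}MString_*F\cong v^{-1}W_*F$.
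\end{cor}

The fibre of $\Phi$ has finite homotopy groups. We do not determine it, and we do not settle the conjecture that $\sigma$ has a section before localization. We do show that the literal analogue of the splitting of $MSpin$ is false. Note that $H\F_2$, $ko$, $\tmf_1(3)$ and their connective covers are finite $\tmf$-modules.

\begin{thm}\label{nofinite}
There is no finite set of finite $\tmf$-modules such that $MString$ is equivalent, as a 2-local spectrum, to a wedge of suspensions of its members.
\end{thm}

The construction of $\Phi$ follows the plan of \cite{ABP}, where partitions without 1's are used. We use partitions without 1's, 2's and 3's. The characteristic classes are monomials in Pontryagin classes of level $\Gamma_0(3)$ and their multiplicative norms. Pontryagin classes in $\TMF_1(3)$ and $\TMF_0(3)$ were introduced by Laures \cite{Laures} and by Laures and Olbermann \cite{LO}, and ours are connective variants of these. The choice of monomials is dictated by the way the classes change with the level structure.

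The main step is to show that $\Phi$ is injective in $K(1)$- and $K(2)$-homology. A key lemma says that $\sigma$ is injective on the homology classes which are annihilated by $p_4,p_5,\ldots$. Like the argument of \cite{LS}, it uses the description of $BU\six$ by Ando, Hopkins and Strickland \cite{AHS}. Surjectivity then follows from a count of rational ranks.

\section{A basis for the ring of Pontryagin classes}

Let $S=\F_2[p_4,p_5,\ldots]$. The {\em weight} $|f|$ of a monomial $f$ is the sum of its indices and its {\em length} is the number of factors. Define a ring map $S\to S[\![t]\!]$, $f\mapsto\sum_i D_i(f)t^i$, by
\begin{equation}\label{D}
D_i(p_k)=\binom{k+i}{i}p_{k+i}.
\end{equation}
It describes the substitution $s\mapsto s+t$ in the series $\sum p_ks^k$, so that $D_iD_j=\binom{i+j}{i}D_{i+j}$. Hence $D_1$ and $D_2$ generate an exterior algebra $\Lambda$, and $D_3=D_1D_2$. These operators preserve the length. The operator $D_1$ is a derivation and
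$$D_2(fg)=D_2(f)g+D_1(f)D_1(g)+fD_2(g).$$
Their nonzero values on generators are
$$D_1p_{2k}=p_{2k+1},\qquad D_2p_{4k}=p_{4k+2},\qquad D_2p_{4k+1}=p_{4k+3}.$$
Let $\partial$ be the derivation which agrees with $D_2$ on generators. It preserves the subring $S'=\F_2[p_4,p_6,p_8,\ldots]$.

\begin{definition}
Let ${\cat B}_4$ be the set of all monomials i.e. products of the $p_{4k}$, including 1. Choose a set ${\cat B}_2$ of monomials in $S'$ whose images under $\partial$ form a basis of $\partial S'$. Choose a set ${\cat B}_1$ of monomials in $S$ whose images under $D_3$ form a basis of $D_3S$.
\end{definition}

\begin{prop}\label{basis}
Write $f_i=D_if$. The following elements form a basis of $S$:
\begin{align*}
&f^4 &&(f\in{\cat B}_4),\\
&f^2,\ ff_1,\ ff_2,\ ff_2+f_1^2,\ ff_3+f_1f_2,\ f_2^2+f_1f_3&&(f\in{\cat B}_2),\\
&f,\ f_1,\ f_2,\ f_3&&(f\in{\cat B}_1).
\end{align*}
The set ${\cat B}_j$ has $m_j(d)$ elements of weight $d$.
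\end{prop}

\begin{proof}
We first compute the Margolis homology of $S$. The $D_1$-homology is the ring of squares of elements of $S'$. The operator $\partial$ preserves the number of factors of odd index, and $D_2-\partial$ raises it. Filter $S$ by this number. Since the $\partial$-homology of $S$ is $\F_2[p_{4k}^2,p_{4k+1}^2]$, the inclusion of this subring is an isomorphism in $D_2$-homology. The formula $D_2(g^2)=(D_1g)^2$ then gives
$$H(S;D_2)=\F_2[p_{4k}^4\mid k\geq 1].$$

Denote the six elements which belong to $f\in{\cat B}_2$ by $e_0,e_1,e_2,e_2+e_2',e_3,e_4$. One has
$$D_2e_0=e_2'=D_1e_1,\qquad D_2e_1=e_3=D_1e_2,\qquad D_2e_2=e_4,$$
and all other values of $D_1$ and $D_2$ on $e_0,e_1,e_2,e_2',e_3,e_4$ vanish. These formulas define an abstract $\Lambda$-module $L$ of dimension 6. It is annihilated by $D_3$, its $D_2$-homology is zero, and its $D_1$-homology has the basis $e_0,e_4$. The elements in the statement give a map of $\Lambda$-modules
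$$\varphi\colon \bigoplus_{{\cat B}_4}\F_2\ \oplus\ \bigoplus_{{\cat B}_2}L\ \oplus\ \bigoplus_{{\cat B}_1}\Lambda\lra S$$
which is an isomorphism in $D_2$-homology. For $f\in S'$ the class of $e_4$ in $D_1$-homology is $(\partial f)^2$. Indeed, $f_1f_3$ is a boundary, and so is the square of any monomial with a factor of odd index. Since the $\partial$-homology of $S'$ is $\F_2[p_{4k}^2]$, the elements $g^2$, $f$, $\partial f$ with $g\in{\cat B}_4$, $f\in{\cat B}_2$ form a basis of $S'$. Hence $\varphi$ is an isomorphism in $D_1$-homology as well, and it is a stable equivalence by \cite[Part III, \S16]{Adams}.

By the choice of ${\cat B}_1$, the free summand is mapped injectively onto a submodule $F$ with $D_3F=D_3S$. Since $F$ is injective, $D_3$ annihilates $S/F$. The map from the other summands to $S/F$ is therefore a stable equivalence between modules of finite type without free summands. Such a map is an isomorphism.

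The three equations which define the $N_j$ are now the Poincar\'e series of $H(S;D_2)$, $H(S;D_1)$ and $S$.
\end{proof}

\section{Characteristic classes with level structure}

We collect some facts from \cite{MR, LN, HL, Mathew, Sto}. The spectrum $\tmf_1(3)$ has the coefficients $A=\Z_{(2)}[a_1,a_3]$ and the formal group of the curve
$$y^2+a_1xy+a_3y=x^3,\qquad \Delta=a_3^3(a_1^3-27a_3).$$
It is a form of $BP\langle 2\rangle$ with $v_1\equiv a_1$ and $v_2\equiv a_3$. As a $\tmf$-module it is $DA(1)\wedge\tmf$, where $DA(1)$ is a finite complex with even cells and top cell in dimension 12. The ring $A'=\pi_*\tmf(3)$ is polynomial over $\Z_{(2)}[\zeta_3]$ on two generators of degree 2, and it is finite and free over $A$. Let ${\mathfrak m}$ be its homogeneous maximal ideal.

Let $t_i\in A'_4$ be the $x$-coordinate of the points of order 3 in $\ell_i$, so that $t_1=0$. The $t_i$ are the roots of
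$$3t^4+a_1^2t^3+3a_1a_3t^2+3a_3^2t .$$
Hence they lie in ${\mathfrak m}$, and $t_i-t_j$ divides a power of $\Delta$ for $i\neq j$.

Let $u$ be a coordinate on the formal group and $\bar u$ its formal inverse. The function $z=1/x=u^2+\cdots$ generates the ring of power series which are invariant under $u\mapsto \bar u$. For a sum $V$ of complex line bundles, regarded as a real bundle, we have
$$c(V\otimes\CC)=\prod_i\bigl(1+(u_i+\bar u_i)+u_i\bar u_i\bigr).$$
Thus $c_{2k}(V\otimes\CC)$ is a power series in the elementary symmetric functions $e_k(z_1,z_2,\ldots)$, and it is congruent to $(-1)^ke_k$ modulo $(a_1,a_3)$. Conversely, there is a unique power series in the $c_{2i}(V\otimes\CC)$ which gives $e_k$. It defines the {\em Pontryagin class}
$$p_k\in\tmf_1(3)^{4k}BO,$$
whose reduction in mod 2 cohomology is $w_{2k}^2$.

An element of $G$ which takes $\ell_1$ to $\ell_i$ replaces $x$ with $x-t_i$. In $\tmf(3)^*BU$ it therefore takes $p_k$ to $p_k(t_i)$, where
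\begin{equation}\label{change}
p_k(t)=e_k\Bigl(\frac{z_1}{1-tz_1},\frac{z_2}{1-tz_2},\ldots\Bigr)=\frac{\sum_{i\geq0}\binom{k+i}{i}(-t)^ip_{k+i}}{\sum_{i\geq0}(-t)^ip_i}.
\end{equation}
For a monomial $f$ in the $p_k$, write $f(t)$ for the same monomial in the $p_k(t)$.

\begin{prop}\label{classes}
For each monomial $f$ of weight $d$ and $j=1,2,4$ there is a class in $Y_j(d)^0BO$ whose image in $\tmf(3)^{4jd}BU$ is $f(t_1)\cdots f(t_j)$.
\end{prop}

\begin{proof}
By Hill and Meier \cite{HM}, the action of $C_2=\{\pm1\}$ makes $\tmf_1(3)$ a connective, Real oriented $C_2$-spectrum. Moreover, each element of $\pi_{2m}$ lifts to $\pi^{C_2}_{m\rho}$, where $\rho$ is the regular representation. Choose $u$ to come from a Real orientation. Then each power series of degree $4d$ in the Chern classes lifts to degree $2d\rho$ in the equivariant cohomology of the Real space $BU$. The complexification $BO\to BU$ is equivariant for the trivial action on $BO$. Hence $f$ lifts to a map
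$$\Sigma^\infty_+BO\lra \bigl(S^{2d\rho}\wedge\tmf_1(3)\bigr)^{C_2}\lra\bigl(S^{2d\rho_1}\wedge\tmf(3)\bigr)^{hH_1}.$$
It is null on the $(2d-1)$-skeleton because the middle term is $2d$-connective.

Let $R$ be the function spectrum $F(BO_+,\tmf(3))$, an $E_\infty$-ring with an action of $G$. The map above is a $G$-equivariant family of maps $S^{-2d\rho_\ell}\to R$, indexed by the lines $\ell\in G/H_1$. Here $\rho_\ell$ is spanned by the nonzero vectors of $\ell$. The product over $\ell_1,\ldots,\ell_j$ is an $H_j$-equivariant map
$$S^{-2d\rho_j}\lra R^{\wedge j}\lra R .$$
This is a class in the cohomology of $BO$ with values in $(S^{2d\rho_j}\wedge\tmf(3))^{hH_j}$. By naturality it vanishes on the $(2d-1)$-skeleton, and so it lifts to $Y_j(d)$.
\end{proof}

\begin{definition}
For $f\in{\cat B}_j$ let $\Phi_{j,f}\colon MString\to Y_j(|f|)$ be the product of this class with the Thom class $\sigma$. The connectivities of the targets tend to infinity, so that their product is the wedge $W$. Let $\Phi$ be the map with the components $\Phi_{j,f}$.
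\end{definition}

We need two properties of the summands. Write $q$ for a variable of degree 4 and $\binom{4}{j}_q$ for the Gaussian binomial coefficient.

\begin{lemma}\label{summands}
The spectrum $Y=Y_j(d)$ has finite type. Moreover:
\begin{enumerate}
\item The Poincar\'e series of $\pi_*Y\otimes\Q$ is $q^{jd}\binom{4}{j}_q(1-q^2)^{-1}(1-q^3)^{-1}$.
\item For $v=a_1$ or $a_3$, the $A[v^{-1}]$-module $v^{-1}\pi_*(DA(1)\wedge Y)$ is even and projective.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $H=H_j$ and $Y'=(S^{2d\rho_j}\wedge\Tmf(3))^{hH}$. This is the spectrum of global sections of the sheaf
$${\cat Y}(U)=\bigl(S^{2d\rho_j}\wedge{\cat O}^{top}(U\times_{\Mbar}\Mbar(3))\bigr)^{hH}$$
on the compactified moduli stack $\Mbar$ of elliptic curves. The covering $\Mbar(3)\to\Mbar$ is finite and flat, and its inertia groups have order 1 or 3. Hence a Sylow 2-subgroup of $H$ acts freely. For affine $U$ the homotopy fixed point spectral sequence is thus concentrated on the 0-line, and the invariants are a direct summand. It follows that ${\cat Y}$ is even and locally free of finite rank. By \cite{MM}, $Y'$ is a dualizable $\Tmf$-module, and so its homotopy groups are finitely generated.

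The cofibre of $Y\to Y'$ is bounded above and has finitely generated homotopy groups. Hence $Y$ has finite type, and we may prove (2) for $Y'$. The spectrum $DA(1)\wedge Y'=\Tmf_1(3)\wedge_{\Tmf}Y'$ consists of the sections of ${\cat Y}$ over $\Mbar_1(3)$, the weighted projective line of $A$. Inverting $v$ gives the sections over the affine chart $v\neq0$. This proves (2).

Rationalization commutes with the homotopy fixed points which define $Y'$, by the description of ${\cat Y}$. It also commutes with homotopy fixed points of spectra which are bounded above. Therefore $\pi_*Y\otimes\Q=\Sigma^{4jd}(A'\otimes\Q)^{H}$. For $j=4$ and $j=1$ the invariants are $\Q[c_4,c_6]$ and $\Q[a_1^2,a_1a_3,a_3^2]$. The group $H_2\cap SL_2(\F_3)$ is cyclic of order 4 and a generator has the eigenvalues $\pm i$ on forms of weight one. The other coset of $H_2$ conjugates $\zeta_3$. So the invariants for $j=2$ have the series $(1+q^2)(1-q)^{-1}(1-q^2)^{-1}$. In each case we obtain (1).
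\end{proof}

\section{The Morava $K$-homology of $MString$}

\begin{convention}
In this section $n$ is 1 or 2 and $h=2^n-1$. For $n=1$ set $v=a_1$ and $k=\tmf_1(3)/(2,a_3)$. For $n=2$ set $v=a_3$ and $k=\tmf_1(3)/(2,a_1)$. Then $k_*=\F_2[v]$, and $K=v^{-1}k$ is a form of $K(n)$. Ordinary homology has coefficients in $\F_2$, and $\alpha(r)$ is the number of ones in the binary expansion of $r$.
\end{convention}

The first differential in the Atiyah-Hirzebruch spectral sequence for $k$ is $vQ_n$. Suppose $X$ is connective of finite type and that its Margolis homology $H_*(X;Q_n)$ is even. Then there are no further differentials. The quotient $\bar k_*X$ of $k_*X$ by its $v$-torsion is a free $k_*$-module with
$$\bar k_*X/v=H_*(X;Q_n),\qquad v^{-1}\bar k_*X=K_*X .$$
The product of $k$ is not commutative. This causes no harm, since all rings below are subrings or quotients of rings which come from $\tmf_1(3)$.

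Recall from \cite{Mathew} that $H_*\tmf=\F_2[\zeta_1^8,\zeta_2^4,\zeta_3^2,\zeta_4,\ldots]$, and that $Q_n\zeta_i=\zeta_{i-n-1}^{2^{n+1}}$. This gives
\begin{equation}\label{tmfQ}
\begin{aligned}
H_*(\tmf;Q_1)&=\F_2[\zeta_1^8,\zeta_3^2,\zeta_4^2,\ldots]/(\zeta_i^4\mid i\geq3),\\
H_*(\tmf;Q_2)&=\F_2[\zeta_2^4,\zeta_3^2,\zeta_4^2,\ldots]/(\zeta_i^8\mid i\geq2).
\end{aligned}
\end{equation}
In the same way, $H_*(\tmf_1(3);Q_n)$ is generated by the $\zeta_i^2$ and contains $H_*(\tmf;Q_n)$. In particular, $H_*MU$ maps onto it. Set
$$B=\bar k_*\tmf(3).$$
Since $A'$ is free over $A$, the map $H_*(\tmf;Q_n)\to B/v$ is injective. The quotient of $\tmf_1(3)$ by $a_3$ or by $a_1^3-27a_3$ has the homology of $ku$, and hence has even $K$-homology. It follows that $\Delta$ acts injectively on $B$.

We turn to $BString$. Stong's results \cite{Stong} (see also \cite{BM, HR}) say that
$$H^*BString=\F_2[w_r\mid \alpha(r-1)\geq3],$$
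and that the image of $H^*BU$ in $H^*BU\six$ is a polynomial ring with one generator in each degree $2i$ with $\alpha(i-1)\geq2$. Let $\cat R$ be the set of even $r$ with $\alpha(r-1)\geq3$ and $\alpha(r+2h)\leq2$.

\begin{lemma}\label{margolis}
The ring $H^*(BString;Q_n)$ is polynomial on classes $x_r$ of degree $r\in{\cat R}$, and on the $w_r^2$ for the remaining even $r$ with $\alpha(r-1)\geq3$. Each $x_r^2$ is a polynomial in the classes $w_{2i}^2$. The map to $H^*BU\six$ is injective.
\end{lemma}

\begin{proof}
For even $r$ we have $Q_nw_r\equiv w_{r+2h+1}$ modulo decomposables. If $w_m$ is a generator of odd degree, then $m\geq15$ and $r=m-2h-1$ satisfies
$$\alpha(r-1)=\alpha(m-1-2^{n+1})+1\geq\alpha(m-1)\geq3 .$$
Hence we may replace each odd generator with the corresponding $Q_nw_r$ and write
$$H^*BString=\F_2[w_r,Q_nw_r\mid r\notin{\cat R}]\otimes\F_2[w_r\mid r\in{\cat R}],$$
where $r$ runs through the degrees of the even generators. Filter by the degree of the second factor. For $r\in\cat R$ the class $Q_nw_r$ has filtration less than $r$, since each of its terms contains a generator of degree at least 15 from the first factor. So the homology of the associated graded is
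$$\F_2[w_r^2\mid r\notin{\cat R}]\otimes\F_2[w_r\mid r\in{\cat R}].$$
It is even, and the first claim follows with cycles $x_r\equiv w_r$ modulo lower filtration. The second claim holds because the squares of the odd generators are boundaries.

The boundaries lie in the ideal $I$ of the odd generators. Our generators remain algebraically independent modulo $I$, and so the Margolis homology injects into $H^*BString/I$. Since $w_{2i}$ restricts to $c_i$, this quotient maps onto the image of $H^*BU$ in $H^*BU\six$. The two rings have the same Poincar\'e series.
\end{proof}

The set $\cat R$ is found by writing $r+2h=2^a+2^b$ with $a\geq b\geq1$. It is the disjoint union of
$${\cat R}_0=\begin{cases}\{2^{a}-2,\ 2^{a-1}\mid a\geq4\}&\text{for }n=1,\\ \{2^{a}-2,\ 2^{a}-4\mid a\geq4\}&\text{for }n=2,\end{cases}$$
and
$${\cat R}_1=\{2\nu_{i,j}\mid i\geq2,\ j\geq1\},\qquad \nu_{i,j}=2^j(2^i+2^n)-h.$$
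By \eqref{tmfQ}, the Poincar\'e series of $H_*(\tmf;Q_n)$ is that of an exterior algebra with generators in the degrees ${\cat R}_0$.

Use the Thom class given by $\sigma$ to identify
$$P=\bar k_*MString\cong\bar k_*BString .$$
The map $k_*BU\six\to P$ is onto by Lemma \ref{margolis}. Hence the $k_*$-linear dual $P^*$ is a subring of $k^*BU\six$, and an element of $P^*$ is divisible by $v$ if it is so in $k^*BU\six$. The ring $P^*$ contains the classes $p_i$ and acts on $P$ by cap products. Since $w_2$, $w_4$ and $w_6$ vanish on $BString$, we have
\begin{equation}\label{low}
p_1,\,p_2,\,p_3\in vP^* .
\end{equation}
Define
$$P'=\{x\in P\mid p_i\cap x=0\text{ for all }i\geq4\}.$$
This is a $P^*$-submodule, and $P'/v$ is a subspace of $H_*(BString;Q_n)$.

\begin{lemma}\label{primitives}
For each $r\in{\cat R}_1$ there is a nonzero primitive element in $H^r(BString;Q_n)$ which annihilates $P'/v$.
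\end{lemma}

\begin{proof}
By \cite{AHS}, the algebra $k_*BU\six$ is generated by the image of the map from $(\CC P^\infty)^3$ which classifies $\prod(1-L_i)$. Hence a primitive element of $P^*$ is divisible by $v$ if and only if its restriction to $(\CC P^\infty)^3$ is. The Newton class $s_\nu=\sum z_i^\nu$ is primitive and restricts to $\delta(z^\nu)$, where
$$\delta\phi=\phi(u_1+_Fu_2+_Fu_3)+\sum_{a<b}\phi(u_a+_Fu_b)+\sum_a\phi(u_a).$$
The operator $\delta$ commutes with squaring. Modulo $v$ the formal group law is additive, so $\delta(u^\nu)$ is nonzero modulo $v$ precisely if $\alpha(\nu)\geq3$.

Modulo $v^2$ we have $[2](u)\equiv vu^{h+1}$ and hence $\bar u\equiv u+vu^{h+1}$. The product $u\bar u$ is a power series in $z$ whose coefficients are even powers of $v$ or zero, for degree reasons. Therefore $z\equiv u^2+vu^{2+h}$, and for odd $\nu$ we obtain
\begin{equation}\label{newton}
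\delta(z^\nu)\equiv\delta(u^\nu)^2+v\,\delta(u^{2\nu+h})\mod v^2 .
\end{equation}

Fix $i\geq2$ and write $\nu_j=\nu_{i,j}$. These numbers are odd, $\nu_0=2^i+1\geq5$, and $\nu_{j+1}=2\nu_j+h$. We construct primitives $y_j\in P^*$ of degree $2\nu_j$ such that
\begin{enumerate}
\item[(a)] $y_j$ restricts to $\delta(u^{\nu_j})$ modulo $v$,
\item[(b)] $y_j\cap P'\subset vP'$.
\end{enumerate}
Since $\alpha(\nu_0)=2$ we can take $y_0=0$. Given $y_j$, formula \eqref{newton} shows that
$$y_{j+1}=(s_{\nu_j}+y_j^2)/v$$
exists and satisfies (a). On $P'$ the class $s_{\nu_j}$ acts as a polynomial in $p_1,p_2,p_3$ of weight at least 5. Each term has at least two factors, and so it maps $P'$ into $v^2P'$ by \eqref{low}. The same is true for $y_j^2$, whence (b). Finally, $\alpha(\nu_j)=j+2$, so that $y_j$ is nonzero modulo $v$ for $j\geq1$.
\end{proof}

\begin{lemma}\label{key}
The map $\sigma_*\colon P'/v\to H_*(\tmf;Q_n)$ is injective.
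\end{lemma}

\begin{proof}
Let $C$ be the quotient of the Hopf algebra $H^*(BString;Q_n)$ by the Hopf ideal which is generated by all $w_{2i}^2$, $i\geq1$, and by the primitives of Lemma \ref{primitives}. This ideal annihilates $P'/v$ because $w_{2i}^2$ is the reduction of $p_i$. Hence $P'/v$ is contained in the dual of $C$. It suffices to show that the map of coalgebras
$$\sigma^*\colon H^*(\tmf;Q_n)\lra H^*(BString;Q_n)\lra C$$
is onto.

A decomposable primitive is a square \cite[Proposition 4.21]{MiMo}. Since the Hopf algebra is even, its nonzero primitives in degrees congruent to 2 modulo 4 are indecomposable. So the primitives of Lemma \ref{primitives} can serve as the generators in the degrees ${\cat R}_1$. By Lemma \ref{margolis}, $C$ is generated by the $x_r$ with $r\in{\cat R}_0$, and their squares vanish. Thus in each degree $C$ has at most the dimension of $H^*(\tmf;Q_n)$, and it is enough to show that $\sigma^*$ is injective.

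This can be checked on primitives. By \eqref{tmfQ} there is one in each degree $2^a-2$, $a\geq4$, and one more in degree 8 if $n=1$, or in degree 12 if $n=2$. The ring map $H_*MString\to H_*\tmf$ is onto \cite{BM}. It remains onto in $Q_n$-homology: the $\zeta_i^2$ with $i\geq4$ lift to squares, and all classes of degree at most 14 are cycles. Hence the primitives are nonzero in $H^*(BString;Q_n)$. Those of degree 8 or 12 are nonzero in $C$ because the ideal begins in degree 16. The others are indecomposable, and the ideal has no generator in degree $2^a-2$.
\end{proof}

Let $\Pi=A'[\![p_1,p_2,\ldots]\!]\subset\tmf(3)^*BU$. The product of $g\in\Pi$ with the Thom class $\sigma$ is a map from $MU\six$ to a suspension of $\tmf(3)$. We describe its effect in $K$-homology. Over $B$ there are two versions $z$ and $z'$ of the function $1/x$, which come from $k$ and from $\tmf(3)$. The ring $B[\![u]\!]$ is free over $B[\![z]\!]$ on $1$ and $u$, and $u-\bar u$ is not a zero divisor. So the invariant series $z'$ has the form
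$$z'=z+\beta_1z^2+\beta_2z^3+\cdots,\qquad\beta_i\in B .$$
This substitution expands $g$ as a series $\sum_Ib_I(g)\,p^I$ in the Pontryagin classes of $k$. Here $I$ runs through the partitions and $b_I(g)\in B$. The induced map in $K$-homology is
\begin{equation}\label{pairing}
\langle g,x\rangle=\sum_Ib_I(g)\,\sigma_*(p^I\cap x)\in v^{-1}B .
\end{equation}
The sum is finite and only depends on the image of $x$ in $K_*MString=v^{-1}P$.

Let ${\mathfrak a}$ and ${\mathfrak j}$ be the closed ideals $(p_1,p_2,\ldots)$ and $(p_4,p_5,\ldots)$ of $\Pi$. Products of ideals are understood to be closed. The substitution takes $p_i$ to a series in the ideal $(p_i,p_{i+1},\ldots)$, since the result vanishes on sums of fewer than $i$ line bundles. Moreover, this series is $p_i$ plus terms of higher weight. Call a partition {\em admissible} if all its parts are at least 4.

\begin{lemma}\label{detect}
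For each $m\geq0$ and each admissible partition $J$ of length $m$, let $g_J\in\Pi$ be homogeneous with $g_J\equiv p^J$ modulo ${\mathfrak a}{\mathfrak j}^m$. If $x\in K_*MString$ satisfies $\langle g_J,x\rangle=0$ for all $J$, then $x=0$.
\end{lemma}

\begin{proof}
Suppose $x\neq0$. Let $m$ be the greatest length of an admissible $J$ with $p^J\cap x\neq0$. Multiply $x$ by a power of $v$ so that the classes $x_J=p^J\cap x$, for admissible $J$ of length $m$, all lie in $P$ but not all in $vP$. They lie in $P'$ by the choice of $m$. Choose $J$ of maximal weight with $x_J\notin vP'$, and consider the sum \eqref{pairing} for $g_J$.

Only partitions $I$ with at least $m$ parts $\geq4$ occur. The terms with more than $m$ such parts vanish. Those with exactly $m$ such parts and an additional small part lie in $vB$ by \eqref{low}. The remaining $I$ are admissible of length $m$. For these, $b_I(g_J)\neq0$ implies that $I=J$ or that $I$ has higher weight than $J$. Since $b_J(g_J)=1$ we get
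$$\langle g_J,x\rangle\equiv\sigma_*(x_J)\mod vB .$$
This is nonzero by Lemma \ref{key}.
\end{proof}

\begin{prop}\label{injective}
The map $\Phi_*\colon K_*MString\to K_*W$ is injective.
\end{prop}

\begin{proof}
Let $x$ be a homogeneous element of the kernel and set
$$M=\{g\in\Pi\mid\langle g,x\rangle=0\}.$$
This is a graded $G$-invariant $A'$-submodule. It contains every series whose terms all have sufficiently high weight. If $(t_i-t_j)g$ lies in $M$ for some $i\neq j$ then so does $g$, because $\Delta$ acts injectively on $B$. By Proposition \ref{classes}, $M$ contains $f(t_1)\cdots f(t_j)$ for all $f\in{\cat B}_j$.

Let $S_m\subset S$ be spanned by the monomials of length $m$. Reduction modulo ${\mathfrak a}$ and ${\mathfrak m}$ maps $M\cap{\mathfrak j}^m$ to $\F_4\otimes S_m$. We claim that the image contains the basis elements of length $m$ from Proposition \ref{basis}. Note that by \eqref{D} and \eqref{change}, the series $f(t)$ reduces to $\sum f_it^i$.

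For $f\in{\cat B}_4$ the product $f(t_1)\cdots f(t_4)$ reduces to $f^4$. For $f\in{\cat B}_1$ all four values $f(t_i)$ lie in $M$. Hence so do the divided differences $f[t_1,\ldots,t_{a+1}]$ for $0\leq a\leq3$. Since the $t_i$ lie in ${\mathfrak m}$, these reduce to $f_a$.

For $f\in{\cat B}_2$ consider the series $(t-s)f(s)f(t)$. All its values at the pairs $(t_i,t_j)$ lie in $M$, since $G$ acts doubly transitively on the lines. Its divided differences in both variables lie in $M$ as well, and they reduce to
$$f_{a-1}f_b+f_af_{b-1},\qquad 0\leq a<b\leq3,$$
with $f_{-1}=0$. These are the six elements in Proposition \ref{basis}, and the claim follows.

Modulo terms of high weight, ${\mathfrak j}^m/{\mathfrak a}{\mathfrak j}^m$ is a finitely generated free $A'$-module on admissible monomials. By Nakayama's lemma, $M\cap{\mathfrak j}^m$ maps onto ${\mathfrak j}^m/{\mathfrak a}{\mathfrak j}^m$. Hence $M$ contains elements $g_J$ as in Lemma \ref{detect}, and $x=0$.
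\end{proof}

\section{The splitting}

For $n=1,2$ let $\tilde K$ be the integral lift $a_1^{-1}\tmf_1(3)/a_3$ or $a_3^{-1}\tmf_1(3)/a_1$ of $K$, so that $K=\tilde K/2$. If $K_*X$ is even, then the even part of $\tilde K_*X$ is torsion free.

\begin{lemma}\label{lift}
The module $K_*W$ is even and the reduction $\tilde K_*W\to K_*W$ is onto.
\end{lemma}

\begin{proof}
The two properties hold for $MU$, and they pass from a spectrum to the target of any map which is onto in $K$-homology. Hence they hold for $\tmf_1(3)$. Let $Y=Y_j(d)$. By Lemma \ref{summands}(2) there is a map from a free $\tmf_1(3)$-module on even generators to $DA(1)\wedge Y$ which is a split surjection after inverting $v$. It is onto in $K$-homology, since $v$ acts invertibly on the $K$-homology of each $\tmf_1(3)$-module. The projection $DA(1)\wedge Y\to\Sigma^{12}Y$ is onto in $K$-homology as well.
\end{proof}

\begin{prop}\label{rational}
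The map $\Phi$ is a rational equivalence.
\end{prop}

\begin{proof}
By Lemma \ref{summands}(1) and the third equation for the $N_j$, the rational homotopy of $W$ has the Poincar\'e series $\prod_{k\geq2}(1-q^k)^{-1}$. This is the series of $MString$, and so it suffices to prove injectivity.

Take $n=1$ and let $x\in\pi_*MString$ be an element of infinite order with $\Phi_*x=0$. Its degree is divisible by 4 and one of its Pontryagin numbers is nonzero. This number can be computed in $\tilde K$-theory. Hence the Hurewicz image of $x$ in $\tilde K_*MString$ has the form $2^ey$, where $y$ is not divisible by 2. The even part of $\tilde K_*W$ is torsion free by Lemma \ref{lift}, so $\Phi_*y=0$. The reduction of $y$ contradicts Proposition \ref{injective}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $C$ be the cofibre of $\Phi$. It is rationally trivial by Proposition \ref{rational}. For $n=1,2$, Proposition \ref{injective} shows that $K_*W\to K_*C$ is onto. By Lemma \ref{lift}, $K_*C$ is even and is a quotient of the even part of $\tilde K_*C$. This group is both torsion and torsion free, whence $K_*C=0$.

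For $n\geq3$ the spectrum $\tmf$ is $K(n)$-acyclic, and so is the $\tmf$-module $W$. Any lift of $\zeta_{n+1}$ to $H_*MString$ is mapped to 1 by the derivation $Q_n$. Hence $H_*(MString;Q_n)$ and $K(n)_*MString$ vanish.
\end{proof}

\begin{proof}[Proof of Corollary \ref{periodic}]
Hovey and Ravenel have shown that $DA(1)\wedge MU\six$ is a wedge of suspensions of $BP$ \cite[Corollary 2.2]{HR}. By the thick subcategory theorem, every $MU\six$-module thus lies in the thick ideal generated by $BP$. This applies to $MString$ and $W$. Hence $C\wedge v^{-1}F$ lies in this ideal and is $BP$-local. It is also $BP$-acyclic, because $BP\wedge v^{-1}F$ has the Bousfield class of $K(n)$ \cite{Rav}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nofinite}]
For a spectrum $X$ let $r_X(t)$ be the Poincar\'e series of $\pi_*X\otimes\Q$ divided by the one for $\tmf$. Define $m_X(t)$ in the same way with $H_*(X;Q_2)$. We compare these functions as $t$ tends to 1 from below.

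Let $X$ be a finite $\tmf$-module and let $\chi$ be the Euler characteristic of the finite ${\cat A}(2)_*$-comodule $V=\pi_*(H\F_2\wedge_{\tmf}X)$. Then $H_*(DA(1)\wedge X)$ is the cotensor product of ${\cat A}_*$ and $V$ over the exterior algebra on $\zeta_1,\zeta_2,\zeta_3$. The squarefree monomials in these three classes form a basis of ${\cat A}_*$ over $H_*\tmf_1(3)$, and $Q_2$ acts on them as $\partial/\partial\zeta_3$. Hence the cotensor product is $H_*\tmf_1(3)\otimes V$ with the diagonal action of $Q_2$. It follows that $m_X$ is the Poincar\'e polynomial of $H(V;Q_2)$.

Suppose that $X$ is a summand of the spectrum $MString$. Then $H(V;Q_2)$ and $\pi_*X\otimes\Q$ are even. The number $r_X(1)$ is the rank of $\pi_*X\otimes\Q$ over $\Q[c_4,c_6]$, and we obtain
$$m_X(1)=\chi=r_X(1).$$
If $\chi=0$ then $m_X=0$ and $X$ is $K(2)$-acyclic. In this case $r_X=0$ as well, since Pontryagin numbers with values in $L_{K(2)}\tmf_1(3)$ detect $\pi_*MString\otimes\Q$. If $\chi\neq0$ then $m_X/r_X$ tends to 1. Both series are additive, and suspension multiplies them by the same power of $t$. So a splitting as in the statement would force $m/r$ to tend to 1 for $MString$.

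The even generators of $H^*BString$ are the $w_{2l}$ with $l\geq4$ and $l\neq2^i+1$. Hence Lemma \ref{margolis} for $n=2$ gives
$$\frac{m_{MString}(t)}{r_{MString}(t)}=\prod_{i\geq2}\Bigl((1-t^{e_i})\prod_{j\geq1}(1+t^{2\nu_{i,j}})\Bigr),\qquad e_i=4(2^i+1).$$
We have $2\nu_{i,j}\geq2^{j-1}(e_i+6)$. For $0<t<1$ the $i$th factor is thus at most
$$\frac{1-t^{e_i}}{1-t^{e_i+6}}\leq1 .$$
For $i=2$ this bound tends to $20/26$, and we have a contradiction.
\end{proof}

\begin{thebibliography}{AHR10}

\bibitem[ABP67]{ABP} D.~W. Anderson, E.~H. Brown, Jr., and F.~P. Peterson, \emph{The structure of the Spin cobordism ring}, Ann. of Math. (2) \textbf{86} (1967), 271--298.

\bibitem[Ada74]{Adams} J.~F. Adams, \emph{Stable homotopy and generalised homology}, University of Chicago Press, 1974.

\bibitem[AHR10]{AHR} M.~Ando, M.~J. Hopkins, and C.~Rezk, \emph{Multiplicative orientations of $KO$-theory and of the spectrum of topological modular forms}, preprint, 2010.

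\bibitem[AHS01]{AHS} M.~Ando, M.~J. Hopkins, and N.~P. Strickland, \emph{Elliptic spectra, the Witten genus and the theorem of the cube}, Invent. Math. \textbf{146} (2001), 595--687.

\bibitem[BM80]{BM} A.~P. Bahri and M.~E. Mahowald, \emph{A direct summand in $H^*(MO\langle8\rangle,Z_2)$}, Proc. Amer. Math. Soc. \textbf{78} (1980), 295--298.

\bibitem[Dav82]{Davis} D.~M. Davis, \emph{On the cohomology of $MO\langle8\rangle$}, Contemp. Math., vol.~12, Amer. Math. Soc., 1982.

\bibitem[Dev19]{Dev1} S.~K. Devalapurkar, \emph{The Ando-Hopkins-Rezk orientation is surjective}, arXiv:1911.10534.

\bibitem[Dev20]{Dev2} S.~K. Devalapurkar, \emph{Higher chromatic Thom spectra via unstable homotopy theory}, arXiv:2004.08951.

\bibitem[DM10]{DM} D.~M. Davis and M.~Mahowald, \emph{Connective versions of $TMF(3)$}, arXiv:1005.3752.

\bibitem[HL16]{HL} M.~Hill and T.~Lawson, \emph{Topological modular forms with level structure}, Invent. Math. \textbf{203} (2016), 359--416.

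\bibitem[HM17]{HM} M.~Hill and L.~Meier, \emph{The $C_2$-spectrum $\mathrm{Tmf}_1(3)$ and its Anderson dual}, Algebr. Geom. Topol. \textbf{17} (2017), 1953--2011.

\bibitem[HR95]{HR} M.~Hovey and D.~C. Ravenel, \emph{The 7-connected cobordism ring at $p=3$}, Trans. Amer. Math. Soc. \textbf{347} (1995), 3473--3502.

\bibitem[Lau16]{Laures} G.~Laures, \emph{Characteristic classes in $TMF$ of level $\Gamma_1(3)$}, Trans. Amer. Math. Soc. \textbf{368} (2016), arXiv:1304.3588.

\bibitem[LN14]{LN} T.~Lawson and N.~Naumann, \emph{Strictly commutative realizations of diagrams over the Steenrod algebra and topological modular forms at the prime 2}, Int. Math. Res. Not. (2014), 2773--2813.

\bibitem[LO16]{LO} G.~Laures and M.~Olbermann, \emph{$TMF_0(3)$-characteristic classes for string bundles}, Math. Z. \textbf{282} (2016), 511--533.

\bibitem[LS19]{LS} G.~Laures and B.~Schuster, \emph{Towards a splitting of the $K(2)$-local string bordism spectrum}, Proc. Amer. Math. Soc. \textbf{147} (2019), 399--410.

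\bibitem[Mat16]{Mathew} A.~Mathew, \emph{The homology of tmf}, Homology Homotopy Appl. \textbf{18} (2016), no.~2, 1--29.

\bibitem[MG95]{MG} M.~Mahowald and V.~Gorbounov, \emph{Some homotopy of the cobordism spectrum $MO\langle8\rangle$}, Contemp. Math., vol.~188, Amer. Math. Soc., 1995.

\bibitem[MM65]{MiMo} J.~W. Milnor and J.~C. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. (2) \textbf{81} (1965), 211--264.

\bibitem[MM15]{MM} A.~Mathew and L.~Meier, \emph{Affineness and chromatic homotopy theory}, J. Topol. \textbf{8} (2015), 476--528.

\bibitem[MR09]{MR} M.~Mahowald and C.~Rezk, \emph{Topological modular forms of level 3}, Pure Appl. Math. Q. \textbf{5} (2009), 853--872.

\bibitem[Rav92]{Rav} D.~C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Annals of Mathematics Studies, vol.~128, Princeton University Press, 1992.

\bibitem[Sto63]{Stong} R.~E. Stong, \emph{Determination of $H^*(BO(k,\dots,\infty),Z_2)$ and $H^*(BU(k,\dots,\infty),Z_2)$}, Trans. Amer. Math. Soc. \textbf{107} (1963), 526--544.

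\bibitem[Sto14]{Sto} V.~Stojanoska, \emph{Calculating descent for 2-primary topological modular forms}, Contemp. Math., vol.~617, Amer. Math. Soc., 2014.

\bibitem[Tok24]{Tokic} L.~Tokic, \emph{$K(2)$-local splittings of finite Galois extensions of $MU\langle6\rangle$ and $MString$}, arXiv:2411.16280.

\end{thebibliography}
\end{document}
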